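\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\prob}{prob}

\begin{document}

\begin{abstract}
We prove that a semisimple simply connected group over a number field
keeps the strong approximation property when a closed subset of
codimension at least two is removed. This answers a question of
Wittenberg for these groups. The proof is a geometric sieve for random
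walks, which also applies to homogeneous spaces and to thin groups.
\end{abstract}

\title[Sieve methods and strong approximation]{Sieve methods and strong
approximation:\\ Subvarieties of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be a number field, $S$ a non-empty finite set of places of $k$
and $\A^S$ the ring of adeles without their $S$-components. A smooth
$k$-variety $X$ satisfies \emph{strong approximation off $S$} if $X(k)$
is dense in $X(\A^S)$. By the theorem of Kneser and Platonov
\cite[Theorem 7.12]{PR}, a semisimple simply connected $k$-group $G$ has
this property exactly when
\begin{equation}\tag{$*$}
\prod_{v\in S}G'(k_v)\text{ is non-compact for every $k$-simple factor
$G'$ of $G$.}
\end{equation}

Wittenberg \cite[Question 2.11]{Wi} asked whether strong approximation
passes from $X$ to $X\setminus Y$ when $Y$ is closed of codimension at
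least two. This is called \emph{arithmetic purity}. If $Y$ is given by
$f_1=\dots=f_r=0$, it asks for points of $X$ which satisfy finitely many
prescribed local conditions and at which the $f_i$ have no common prime
factor elsewhere. The answer is positive for affine space \cite{CX,We}
and for quasi-split simply connected groups \cite{CLX}. The strongest
unconditional result for groups that we know of is due to Cao and Huang:

\begin{thm}[\cite{CH1}]\label{known}
Let $G$ be a semisimple simply connected $k$-group and let $Y\subseteq
G$ be closed of codimension at least two. Then $G\setminus Y$ satisfies
strong approximation off $S$ in the following cases:
\begin{itemize}
\item[a.] $G$ is $k$-simple and $k$-isotropic.
\item[b.] $G$ is a spin group, $S$ is the set of archimedean places and
$(*)$ holds.
\end{itemize}
\end{thm}

The proof fibers $G$ by the orbits of suitable subgroups and, in case
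(b), uses almost prime values of polynomials. In a similar way, the
\emph{geometric sieve} of Ekedahl \cite{Ek} (see also \cite{Po,Bh}, and
\cite{BH,CH2} for quadrics) fibers the ambient variety in order to
eliminate a variable. A general anisotropic group offers little of this
structure. For example, the only non-trivial proper connected subgroups
of the norm one group of a division algebra of degree three are
two-dimensional tori. We give an argument which uses no subgroups, and
prove:

\begin{thm}\label{purity}
Let $G$ be a semisimple simply connected $k$-group which satisfies $(*)$.
\begin{itemize}
\item[1.] If $Y\subseteq G$ is closed of codimension at least two, then
$G\setminus Y$ satisfies strong approximation off $S$.
\item[2.] Let $X$ be a homogeneous space of $G$ and let $U\subseteq X$
be open with complement of codimension at least two. A point of
$U(\A^S)$ lies in the closure of $U(k)$ if and only if its image in
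$X(\A^S)$ lies in the closure of $X(k)$.
\end{itemize}
\end{thm}

In particular, in part 2, strong approximation for $X$ implies it for
$U$. There is no restriction on the stabilizers.

Our starting point is the method by which Lubotzky and Meiri \cite{LM},
following Rivin \cite{Ri} and Kowalski \cite{Ko}, showed that almost all
elements of the Torelli group are pseudo-Anosov. One samples a group by
a random walk, maps it onto a Zariski-dense subgroup of an algebraic
group, and sieves, using property-$\tau$ to control the walk modulo
primes. As in \cite{LM}, a finite symmetric generating set $\Sigma$ of a
group $\Gamma$ is called \emph{admissible} if it satisfies a relation of
odd length. We write $w_n$ for a product of $n$ independent uniformly
chosen elements of $\Sigma$.

Property-$\tau$ controls $w_n$ modulo primes up to $e^{\varepsilon n}$,
for a small $\varepsilon>0$. This suffices for showing that a set is
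small, since any prime may be ignored. For purity no prime may be
ignored, and the numbers $f_i(w_n)$ can have prime factors as large as
$e^{Cn}$. The next theorem deals with all the primes.

\begin{thm}\label{walk}
Let $\Sigma$ be an admissible subset of $\Gamma$ and let
$\rho:\Gamma\to\SL_N(\Q)$ be a homomorphism whose image has a connected
semisimple Zariski closure $G$. Let $Y\subseteq G$ be a closed
$\Q$-subvariety of codimension at least two. There are $C,c>0$ such that
for all $n,P\ge1$
$$\prob\big(\rho(w_n)\in Y \text{ modulo some prime } p>P\big)\le
C\big(P^{-1}+e^{-cn}\big).$$
\end{thm}

The group $\rho(\Gamma)$ may be thin and need not contain unipotent
elements. We also obtain a counting version for anisotropic arithmetic
groups (Theorem \ref{balls}). Here are two applications to a closed
orientable surface $\cS$ of genus $g$. Dunfield and Thurston
\cite[\S8]{DT} studied the homology of random Heegaard splittings one
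prime at a time. We can now treat all the primes together.

\begin{cor}\label{heegaard}
Let $g\ge2$ and let $w_n$ be the walk defined by an admissible subset of
$\MCG(\cS)$. Glue two handlebodies by $w_n$. As $n\to\infty$, the
probability that the first homology group of the resulting $3$-manifold
is cyclic tends to
$$\prod_{p}\frac{1+p^{-1}+\dots+p^{-g}}
{(1+p^{-1})(1+p^{-2})\cdots(1+p^{-g})}.$$
\end{cor}

The second application uses the Prym representations of \cite{LM}.

\begin{cor}\label{torelli}
Let $g\ge3$ and let $w_n$ be the walk defined by an admissible subset of
the Torelli group of $\cS$. There are $C,c>0$ such that the following
holds with probability at least $1-C(P^{-1}+e^{-cn})$. For every
connected double cover $M$ of the mapping torus of $w_n$ and every prime
$p>P$, the $p$-primary torsion of $\Ho_1(M,\Z)$ is cyclic.
\end{cor}

The large primes are handled as follows. Write $w_n=xy$, where $x$ is a
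short initial segment, and take $T$ independent copies $x_1,\dots,x_T$
of $x$. Since $Y$ has codimension two, a polynomial $F$ of degree only
about $\sqrt T$ vanishes on all the translates $x_i^{-1}Y$. If
$x_iy\in Y$ modulo $p$ then $p$ divides $F(y)$. The sieve shows that
$F(y)$ is rarely zero and that different indices rarely give the same
large prime. A non-zero $F(y)$ has $O(n\sqrt T)$ prime factors, so for
large $T$ only a small proportion of the indices can be bad.

Several ingredients are borrowed. The construction of $F$ is an
application of Siegel's lemma, and the same dimension count underlies
the elementary bounds for generalized greatest common divisors in the
sense of \cite{Si}. Lemma \ref{lift} adapts the non-concentration
argument of Bourgain and Gamburd \cite{BG}. The use of expanders for
sieving values of polynomials goes back to \cite{BGS}, and the measures
of Section 4 come from the spectral method of counting lattice points
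\cite{NS,GN}. What is new is the averaging over translates which
combines them.

\section{Subvarieties of codimension two}

\subsection{Heights and reduction modulo primes}

In this section $G\le\SL_N$ is a connected algebraic $\Q$-group of
dimension $m$, and $Y\subseteq G$ is a closed $\Q$-subvariety with
$\dim Y\le m-2$. We assume that $Y$ is not empty, as otherwise there is
nothing to prove.

Let $\cP=\Z[z_0,Z]$, where $Z$ is an $N\times N$ matrix of variables. A
\emph{form} is a homogeneous element of $\cP$, and $\|F\|$ is the sum of
the absolute values of the coefficients of $F$. Let $I$ and $J$ be the
ideals generated by the forms which vanish at $(1,\gamma)$ for all
$\gamma\in G(\overline\Q)$ and all $\gamma\in Y(\overline\Q)$,
respectively. The rings $\cP/I$ and $\cP/J$ are torsion free, so their
graded pieces are free abelian groups. Fix a form $f\in J\setminus I$
and let $e\ge 1$ be its degree.

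For $\gamma\in G(\Q)$ let $\gamma_0$ be the least common denominator of
its entries and put $\hat\gamma=(\gamma_0,\gamma_0\gamma)$. The
\emph{height} $H(\gamma)$ is the largest absolute value of a coordinate
of $\hat\gamma$. We have
$$H(\gamma\gamma')\le NH(\gamma)H(\gamma'),\qquad
H(\gamma^{-1})\le N!\,H(\gamma)^N.$$

Let $G_p$ and $Y_p$ be the sets of matrices over $\F_p$ defined by $I$
and $J$ with $z_0=1$. The set $G_p$ is a group. We say that
\emph{$\gamma\in Y$ modulo $p$} if $p\nmid\gamma_0$ and the reduction of
$\gamma$ lies in $Y_p$. By the Nullstellensatz, any other system of
equations for $Y$ gives the same notion for all but finitely many $p$.

There are an integer $D_0\ge1$ and a constant $C$ such that for every
prime $p\nmid D_0$:
\begin{itemize}
\item[R1.] $\cP/(I,p)$ is a domain in which $f\ne0$, and the reduction
map $G(\Z_p)\to G_p$ is onto.
\item[R2.] $C^{-1}p^m\le|G_p|\le Cp^m$, $|Y_p|\le Cp^{m-2}$ and
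$Y_p\ne G_p$.
\item[R3.] A form of degree $d\ge1$ which is non-zero in $\cP/(I,p)$ has
at most $Cdp^{m-1}$ zeros in $G_p$.
\end{itemize}
Indeed, geometric integrality and smoothness persist modulo almost all
primes (see \cite[9.7.7]{EGA} for the former), which gives R1. R2
follows from the Lang--Weil estimates. R3 follows from B\'ezout's
theorem and the bound $\deg(V)p^{\dim V}$ for the number of
$\F_p$-points of an equidimensional affine variety $V$.

Fix a positive multiple $D$ of $D_0$ and constants $0<\theta\le1$ and
$K\ge1$. For $R\ge2$, a probability measure $\nu$ on $G(\Z[1/D])$ is
called \emph{$R$-spread} if:
\begin{itemize}
\item[1.] $H(\gamma)\le R$ for every $\gamma$ in the support of $\nu$.
\item[2.] $\nu\{\gamma\equiv h \bmod p\}\le Kp^{-m}$ for every prime
$p\le R^\theta$ with $p\nmid D$ and every $h\in G_p$.
\end{itemize}
For the rest of this section, $C$ denotes constants which depend only on
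$G$, $Y$, $D$, $\theta$ and $K$.

\subsection{Non-concentration}

The first lemma is uniform in the coefficients of the form.

\begin{lemma}\label{zero}
If $\nu$ is $R$-spread and $F\notin I$ is a form of degree $d\ge1$, then
$$\nu\{\gamma : F(\hat\gamma)=0\}\le CdR^{-\theta}.$$
\end{lemma}
\begin{proof}
We may assume that $R^\theta>2D$. Choose a prime $q$ with
$R^\theta/2<q\le R^\theta$; it does not divide $D$. The degree $d$ part
of $\cP/I$ is a free abelian group. Hence $F\equiv aF'$ modulo $I$,
where $a$ is a non-zero integer and $F'$ is a form of degree $d$ which
is non-zero in $\cP/(I,q)$. If $\gamma\in G(\Z[1/D])$ and
$F(\hat\gamma)=0$, then the reduction of $\gamma$ is a zero of $F'$ in
$G_q$. By R3 this event has measure at most $Cdq^{m-1}\cdot Kq^{-m}$.
\end{proof}

The definition of a spread measure says nothing about large primes.
Nevertheless, a congruence modulo a very large prime forces an equation
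over $\Q$.

\begin{lemma}\label{lift}
There is $A=A(G,Y)\ge1$ with the following property. If $\nu$ is
$R$-spread, $p>R^A$ is a prime not dividing $D$, and $y\in G(\Z[1/D])$,
then
$$\nu\{x : xy\in Y\text{ modulo }p\}\le CR^{-\theta}.$$
\end{lemma}
\begin{proof}
Let $f_1,\dots,f_r$ be forms which give a basis of the degree $e$ part
of $\cP/I$. The substitution $Z\mapsto Zy$ induces a graded automorphism
of $\cP/(I,p)$. So R1 implies that
$$f(z_0,Zy)=\sum_j c_jf_j\quad\text{in }\cP/(I,p),$$
where the $c_j\in\F_p$ are not all zero.

Let $E$ be the set of $x$ in the support of $\nu$ with $xy\in Y$ modulo
$p$. For $x\in E$ the integer vector
$u(x)=(f_1(\hat x),\dots,f_r(\hat x))$ is orthogonal to $(c_j)$ modulo
$p$. Thus the determinant of any $r$ such vectors is divisible by $p$.
Its absolute value is at most $r!\,(\max_j\|f_j\|)^rR^{er}$. This is at
most $R^A$ for a suitable $A$, because $R\ge 2$. Hence all these
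determinants vanish, and the vectors $u(x)$, $x\in E$, lie in a rational
hyperplane. In other words, a non-trivial integral combination of the
$f_j$ vanishes on $E$. Now apply Lemma \ref{zero}.
\end{proof}

\subsection{An auxiliary form}

\begin{lemma}\label{aux}
Let $R\ge2$ and let $x_1,\dots,x_T\in G(\Z[1/D])$ have height at most
$R$. There is a form $F\notin I$ of degree $d$ such that:
\begin{itemize}
\item[1.] $1\le d\le C\sqrt T$ and $\|F\|\le R^{Cd}$.
\item[2.] If $y\in G(\Z[1/D])$, $p\nmid D$ and $x_iy\in Y$ modulo $p$
for some $i$, then $p$ divides $F(\hat y)$.
\end{itemize}
\end{lemma}
\begin{proof}
We first find few and small linear conditions which force a form into
$J$. The graded ring $(\cP/J)\otimes\Q$ has Krull dimension at most
$m-1$. By Noether normalization it is a finite module over the subring
generated by some linear forms $\ell_1,\dots,\ell_{m-1}\in\cP$. Let
$e_1=1,e_2,\dots,e_s$ be forms which generate this module. There is an
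integer $\kappa\ge1$ such that, for every variable $z$ of $\cP$ and
every $a$,
$$\kappa ze_a\equiv\sum_b c_{z,a,b}(\ell_1,\dots,\ell_{m-1})\,e_b
\pmod J,$$
where $c_{z,a,b}$ is an integral homogeneous polynomial of degree
$\deg e_a+1-\deg e_b$. By induction on $d$, every monomial $\mu$ of
degree $d$ satisfies
$$\kappa^d\mu\equiv\sum_b r_{\mu,b}(\ell_1,\dots,\ell_{m-1})\,e_b
\pmod J,$$
where $r_{\mu,b}$ is integral, homogeneous of degree $d-\deg e_b$, and
$\sum_b\|r_{\mu,b}\|\le C^d$. Each $r_{\mu,b}$ has at most $(d+1)^{m-2}$
coefficients. Send $\mu$ to the list of all these coefficients and
extend linearly. This gives a homomorphism $\lambda$ from the forms of
degree $d$ to $\Z^{n_d}$, where $n_d\le s(d+1)^{m-2}$. The coordinates
of $\lambda(F)$ are bounded by $C^d\|F\|$. If $\lambda(F)=0$ then
$\kappa^dF\in J$, and therefore $F\in J$.

Some $m$ of the matrix entries are algebraically independent on $G$. So
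there is a set $\mathcal M$ of monomials of degree $d$ which is linearly
independent modulo $I$ and satisfies
$$d^m/m!\le|\mathcal M|\le (N^2+1)^d.$$
Choose $d\le C\sqrt T$ so large that $2Tn_d\le|\mathcal M|$.

Write $\widehat{x_i^{-1}}=(u_i,U_i)$. For $F=\sum_{\mu\in\mathcal
M}a_\mu\mu$ put $F_i(z_0,Z)=F(u_iz_0,U_iZ)$. The conditions
$$\lambda(F_1)=\dots=\lambda(F_T)=0$$
are at most $|\mathcal M|/2$ linear equations in the $|\mathcal M|$
unknowns $a_\mu$. Their coefficients are integers of absolute value at
most $B=R^{Cd}$. By Siegel's lemma there is a non-zero integral solution
with $|a_\mu|\le|\mathcal M|B$. The resulting form $F$ is not in $I$ and
satisfies part 1.

Finally, suppose that $x_iy\in Y$ modulo $p$. Since $F_i\in J$, the
prime $p$ divides $F_i(\widehat{x_iy})$. This number equals
$t^dF(\hat y)$, where $t=u_i(x_iy)_0/y_0$ is a unit of $\Z[1/D]$. Hence
$p$ divides $F(\hat y)$.
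\end{proof}

The three lemmas combine to give the sieve which is used in the rest of
the paper.

\begin{prop}\label{sieve}
Let $\nu_1$ be $R_1$-spread and let $\nu_2$ be $R_2$-spread, where
$R_1^A\le R_2^\theta$. Let $x$ and $y$ be independent, with laws $\nu_1$
and $\nu_2$. In the following statements $p$ ranges over the primes
which do not divide $D$.
\begin{itemize}
\item[1.] The probability that $xy\in Y$ modulo some $p>R_2^\theta$ is
at most $CR_1^{-\theta/3}\log R_2$.
\item[2.] For every $P\ge1$, the probability that $xy\in Y$ modulo some
$p>P$ is at most $C(P^{-1}+R_1^{-\theta/3}\log R_2)$.
\end{itemize}
\end{prop}
\begin{proof}
Call $\gamma$ \emph{bad} if $\gamma\in Y$ modulo some $p>R_2^\theta$,
and in that case let $p(\gamma)$ be the least such prime. Let $\beta$ be
the probability that $xy$ is bad. Put $T=\lceil R_1^{2\theta/3}\rceil$.
Take independent $x_1,\dots,x_T,y$, where each $x_i$ has law $\nu_1$ and
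$y$ has law $\nu_2$. The expected number of indices $i$ for which $x_iy$
is bad is $T\beta$.

Let $F$ be the form which Lemma \ref{aux} attaches to $x_1,\dots,x_T$.
It does not depend on $y$, so Lemma \ref{zero} gives
$$\prob(F(\hat y)=0)\le C\sqrt T R_2^{-\theta}.$$
Since $R_1\le R_2$, we have $|F(\hat y)|\le R_2^{C\sqrt T}$. Every prime
$p(x_iy)$ divides $F(\hat y)$. So if $F(\hat y)\ne0$, there are at most
$C\sqrt T\log R_2$ distinct primes among the $p(x_iy)$.

Next fix $i<j$ and condition on $x_i$ and $y$, with $x_iy$ bad. The
prime $p(x_iy)$ is then fixed, and it exceeds $R_1^A$. By Lemma
\ref{lift}, the probability that $x_jy$ is bad with $p(x_jy)=p(x_iy)$ is
at most $CR_1^{-\theta}$.

Every index $j$ with $x_jy$ bad either is the first one with its prime,
or shares its prime with some $i<j$. Taking expectations we get
$$T\beta\le T\cdot C\sqrt TR_2^{-\theta}+C\sqrt T\log R_2
+CT^2R_1^{-\theta}.$$
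By the choice of $T$ this proves part 1.

Now let $P<p\le R_2^\theta$ and condition on $x$. The event $xy\in Y$
modulo $p$ restricts the reduction of $y$ to $|Y_p|$ elements of $G_p$.
By R2 it has probability at most $Cp^{-2}$. Summing over $p$ and adding
part 1 proves part 2.
\end{proof}

\section{Random walks and the geometric sieve}

We use two known results. Let $\Delta\le\SL_N(\Q)$ be finitely generated
with connected semisimple Zariski closure $G$ of dimension $m$, and let
$\Delta_p$ be its reduction modulo $p$, for $p$ outside a suitable
finite set.
\begin{itemize}
\item[a.] (Nori \cite{No}.) The index of $\Delta_p$ in $G_p$ is bounded
independently of $p$.
\item[b.] (Salehi Golsefidy and Varj\'u \cite[Theorem 1]{SGV}.) The
Cayley graphs of the groups $\Delta_p$ with respect to a fixed finite
symmetric generating set of $\Delta$ form a family of expanders.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{walk}]
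Put $\Delta=\rho(\Gamma)$. Choose a multiple $D$ of $D_0$ such that
$\Delta\subseteq G(\Z[1/D])$ and (a), (b) hold for $p\nmid D$. By (b),
the non-trivial eigenvalues of the walk on $\Delta_p$ are uniformly
bounded away from $1$. The odd relation bounds them uniformly away from
$-1$. Hence there is $\sigma<1$ such that for every $p\nmid D$ and
$h\in G_p$
$$\prob(\rho(w_n)\equiv h\bmod p)\le|\Delta_p|^{-1}+\sigma^n\le
Cp^{-m}+\sigma^n.$$
Also $H(\rho(w_n))\le e^{an}$ for some $a\ge1$. So there are $\theta$
and $K$ such that the law of $\rho(w_n)$ is $e^{an}$-spread for every
$n\ge1$.

Choose $0<\delta<1$ with $\delta A\le\theta(1-\delta)$. We may assume
that $n\ge1/\delta$ and $P\ge D$, since otherwise the bound is trivial
for large $C$. Write $\rho(w_n)=xy$, where $x$ comes from the first
$\lfloor\delta n\rfloor$ steps and $y$ from the others. Part 2 of
Proposition \ref{sieve} gives the theorem.
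\end{proof}

For the corollaries, fix a Lagrangian $L$ in a symplectic space of
dimension $2g$. Recall that the Lagrangians which meet $L$ in dimension
$j$ form a stratum of codimension $j(j+1)/2$ in the Lagrangian
Grassmannian. Over $\F_p$ this stratum has
$\binom gj_{\!p}\,p^{(g-j)(g-j+1)/2}$ points, out of a total of
$\prod_{i=1}^g(1+p^i)$.

\begin{proof}[Proof of Corollary \ref{heegaard}]
Let $\rho:\MCG(\cS)\to\Sp(2g,\Z)$ be the action on homology, and let $L$
be the kernel of the map from $\Ho_1(\cS,\Z)$ to the homology of the
handlebody. The group in question is $\Ho_1(\cS,\Z)/(L+\rho(w_n)L)$. It
is cyclic if and only if, for every $p$, the reductions of $L$ and
$\rho(w_n)L$ meet in dimension at most one.

The walk equidistributes in $\Sp(2g,\Z/q\Z)$ for every fixed $q$. So the
probability that this condition holds for all $p\le P$ tends to the
product over $p\le P$ of the proportion of Lagrangians with $j\le1$.
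That proportion is the factor displayed in the corollary. The subvariety
$\{x:\dim(L\cap xL)\ge2\}$ of $\Sp_{2g}$ has codimension three. By
Theorem \ref{walk} the primes $p>P$ change the probability by at most
$C(P^{-1}+e^{-cn})$. Let $n\to\infty$ and then $P\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torelli}]
If the double cover is trivial on the fiber, then $M$ is the mapping
torus of $w_n^2$ and its first homology is torsion free. Otherwise $M$
is the mapping torus of a lift $\tilde w$ of $w_n$ to one of the
finitely many connected double covers $\tilde\cS$ of $\cS$. Let
$\mathcal H$ be the kernel of $\Ho_1(\tilde\cS,\Z)\to\Ho_1(\cS,\Z)$. For
odd $p$ we have
$$\Ho_1(\tilde\cS,\Z_p)\cong\Ho_1(\cS,\Z_p)\oplus(\mathcal
H\otimes\Z_p),$$
and $\tilde w$ acts trivially on the first summand. Thus the $p$-primary
torsion of $\Ho_1(M,\Z)$ is cyclic unless the fixed space of $\tilde w$
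on $\mathcal H/p\mathcal H$ has dimension at least two.

By \cite[Propositions 2--4]{LM}, the action on $\mathcal H$ defines a
homomorphism from the Torelli group onto a finite index subgroup of
$\PSp(2g-2,\Z)$. View $\PSp_{2g-2}$ as a matrix group through its action
on matrices by conjugation. Let $Y$ be the image in it of
$\{x\in\Sp_{2g-2}:\dim\ker(x-1)\ge2\}$. Taking graphs embeds
$\Sp_{2g-2}$ as an open subset of a Lagrangian Grassmannian, and
$\ker(x-1)$ is the intersection of the graph with the diagonal. So $Y$
has codimension three. Apply Theorem \ref{walk} to each $\tilde\cS$.
\end{proof}

A ball in a cocompact lattice is close to being a product of two smaller
balls. This gives the counting version of the sieve.

\begin{thm}\label{balls}
Let $G\le\SL_N$ be simply connected, absolutely almost simple and
anisotropic over $\Q$, with $G(\R)$ non-compact. Let $Y\subseteq G$ be a
closed $\Q$-subvariety of codimension at least two. Let $B_R$ be the set
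of elements of $G(\Z)$ of Euclidean norm at most $R$. There are
$C,\eta>0$ such that for all $P,R\ge1$
$$|\{\gamma\in B_R:\gamma\in Y\text{ modulo some prime }p>P\}|\le
C(P^{-1}+R^{-\eta})|B_R|.$$
\end{thm}
\begin{proof}
We may assume that $P$ and $R$ are large. By \cite{Ma}, $|B_R|$ is
comparable to $R^{\alpha}(\log R)^{\alpha'}$ for some $\alpha>0$ and
$\alpha'\ge0$. By \cite[\S3]{NS} (see also \cite{GN}) together with
\cite{Cl}, there is $\varepsilon>0$ such that every class $h\in G_p$
contains $|B_R|/|G_p|+O(|B_R|^{1-\varepsilon})$ elements of $B_R$,
uniformly in $h$ and in the large primes $p$. So the uniform measure on
$B_R$ is $R$-spread for suitable $D$, $\theta$ and $K$.

Choose $0<\delta<1$ with $\delta A<\theta(1-\delta)$. By a theorem of
Mostow, $G(\R)$ is self-adjoint for some inner product on $\R^N$. Write
$\gamma\in B_R$ in polar form $\gamma=u\exp(X)$. For $t\ge0$ the
operator norm of $\exp(tX)$ is the $t$-th power of that of $\gamma$.
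Since $G(\Z)$ is cocompact in $G(\R)$, we can write $u\exp(\delta X)=xb$
with $x\in G(\Z)$ and $b$ in a fixed compact set. Then
$x^{-1}\gamma=b\exp((1-\delta)X)$. Hence
$$B_R\subseteq B_{R_1}B_{R_2},\qquad R_1=CR^\delta,\quad
R_2=CR^{1-\delta},$$
and $|B_{R_1}||B_{R_2}|\le C(\log R)^{\alpha'}|B_R|$.

By part 1 of Proposition \ref{sieve}, at most
$CR^{-\delta\theta/3}(\log R)^{\alpha'+1}|B_R|$ elements of $B_R$ lie in
$Y$ modulo a prime larger than $R_2^\theta$. Each prime $p$ with
$P<p\le R_2^\theta\le R^\theta$ accounts for at most $Cp^{-2}|B_R|$
elements.
\end{proof}

\section{Strong approximation}

Let $G$ be a semisimple simply connected $k$-group which satisfies
$(*)$. Theorem \ref{purity} also prescribes the archimedean components
outside $S$, and a walk on an arithmetic group need not stay bounded at
these places. We therefore let the walk take place in
$G_S=\prod_{v\in S}G(k_v)$, and afterwards pass to nearby rational
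points.

Let $\A$ be the full ring of adeles of $k$. Normalize the Haar measure
so that $G(k)\backslash G(\A)$ has volume one. Let $\pi$ be the right
regular representation on $L^2(G(k)\backslash G(\A))$, and let $L^2_0$
be the subspace of functions with integral zero. We need
property-$\tau$ in the following form.

\begin{lemma}\label{gap}
There is a compactly supported probability measure $\mu$ on $G_S$ such
that the norm of $\pi(\mu)$ on $L^2_0$ is less than $1$.
\end{lemma}
\begin{proof}
Suppose first that $G$ is absolutely almost simple, and choose $v\in S$
with $G(k_v)$ non-compact. By strong approximation $G(k_v)$ has no
non-zero invariant vectors in $L^2_0$. Clozel's theorem \cite{Cl} says
that the trivial representation is isolated in the automorphic spectrum
of $G(k_v)$. So $G(k_v)$ has no almost invariant vectors in $L^2_0$. By
\cite[Proposition G.4.2]{BHV} we may take for $\mu$ the normalized Haar
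measure on a compact symmetric generating neighborhood of the identity
of $G(k_v)$.

In general $G=\prod_i\Res_{k_i/k}G_i$ with $G_i$ absolutely almost
simple. By $(*)$ each $G_i$ is non-compact at some place above $S$. The
space $L^2(G(k)\backslash G(\A))$ is the tensor product of the
corresponding spaces for the $G_i$, and we take the product of the
measures.
\end{proof}

Put $G^0=\Res_{k/\Q}G$ and fix an embedding $G^0\le\SL_N$ over $\Q$.
Then $G^0(\Q)=G(k)$ and $G^0(\Q_p)=\prod_{v\mid p}G(k_v)$. Let $D$ be a
positive integer such that $G^0(\Z_p)\to G^0_p$ is onto for $p\nmid D$.
Let $V$ be the set of places of $k$ which are archimedean or divide $D$,
and assume that $S\subsetneq V$. For a square-free $q$ prime to $D$ put
$G^0_q=\prod_{p\mid q}G^0_p$.

\begin{prop}\label{measures}
Let $O\subseteq\prod_{v\in V\setminus S}G(k_v)$ be open and non-empty.
There are constants $a,C>0$ and $0<\sigma<1$, and for every large $n$ a
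probability measure $\nu_n$ on $G^0(\Z[1/D])$, such that:
\begin{itemize}
\item[1.] Every $\gamma$ in the support of $\nu_n$ lies in $O$ and
satisfies $H(\gamma)\le e^{an}$.
\item[2.] For every square-free $q$ prime to $D$ and every $h\in G^0_q$,
$$\Big|\nu_n\{\gamma\equiv h\bmod q\}-|G^0_q|^{-1}\Big|\le
C|G^0_q|\sigma^n.$$
\end{itemize}
\end{prop}
\begin{proof}
Choose $\xi\in O$, regarded as an element of $G(\A)$ with trivial
components outside $V\setminus S$. Choose a compact neighborhood
$$W=\prod_{v\in V}W_v\times\prod_{p\nmid D}G^0(\Z_p)$$
of the identity such that the projection of $\xi WW^{-1}$ to the places
of $V\setminus S$ lies in $O$. For measurable sets $E\subseteq\xi W$ and
$E'\subseteq W$, and for $\gamma\in G(k)$, define
$$m_n^{E,E'}(\gamma)=\int_{G_S}\int_{G(\A)}1_E(u)\,
1_{E'}(\gamma^{-1}us)\,du\,d\mu^{*n}(s).$$

Put $\phi_E(u)=\sum_{\gamma\in G(k)}1_E(\gamma u)$. Since $G(k)$ is
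discrete and $W$ is compact, the functions $\phi_E$ and $\phi_{E'}$ are
bounded independently of $E$ and $E'$. Their integrals over
$G(k)\backslash G(\A)$ are $\vol(E)$ and $\vol(E')$. Unfolding and Lemma
\ref{gap} give, for some $0<\sigma<1$,
\begin{equation}\label{unfold}
\sum_{\gamma}m_n^{E,E'}(\gamma)=\langle\pi(\mu)^n\phi_{E'},\phi_E\rangle
=\vol(E)\vol(E')+O(\sigma^n),
\end{equation}
uniformly in $E$ and $E'$. Write $m_n=m_n^{\xi W,W}$. Its total mass is
$\vol(W)^2+O(\sigma^n)$, which is positive for large $n$. Let $\nu_n$ be
its normalization.

If $m_n(\gamma)>0$ then $\gamma=usw^{-1}$, where $u\in\xi W$, $w\in W$
and $s$ is a product of $n$ elements of the support of $\mu$. Thus
$\gamma\in G^0(\Z[1/D])$ and $\gamma\in O$. The real absolute values of
the entries of $\gamma$, and their $p$-adic absolute values for
$p\mid D$, are bounded by $C^n$. This proves part 1.

The element $s$ has trivial components at the primes dividing $q$, so
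$\gamma\equiv uw^{-1}$ modulo $q$. For $t\in G^0_q$ let $E_t$ and $E'_t$
be the sets of elements of $\xi W$ and of $W$ which reduce to $t$. Each
has volume $\vol(W)/|G^0_q|$. By \eqref{unfold},
$$\sum_{\gamma\equiv h}m_n(\gamma)=\sum_{t\in G^0_q}\sum_\gamma
m_n^{E_{ht},E'_t}(\gamma)=\frac{\vol(W)^2}{|G^0_q|}+O(|G^0_q|\sigma^n).$$
Dividing by the total mass proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{purity}]
We start with part 1. Let $f_1,\dots,f_r\in k[G]$ define $Y$, which we
may assume to be non-empty, and put $U=G\setminus Y$. Fix a smooth model
$\mathcal G$ of $G$ outside finitely many places. For almost all $v$ let
$\mathcal U(\cO_v)$ be the set of points of $\mathcal G(\cO_v)$ at which
some $f_j$ is a unit.

Consider the norm from $k$ to $\Q$ of $\sum_jt_jf_j$, as a polynomial in
$t_1,\dots,t_r$. Its coefficients are regular functions on $G^0$. Let
$Y^0$ be their common zero set. Over $\overline\Q$ the group $G^0$ is
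the product of the conjugates of $G$, and $Y^0$ is the set of tuples
with at least one coordinate in the corresponding conjugate of $Y$. So
$Y^0$ has codimension at least two. If all the $f_j(\gamma)$ vanish
modulo a place above $p$, then all the coefficients of the norm vanish
modulo $p$. Hence, for all but finitely many $p$,
\begin{equation}\label{norm}
\gamma\in G^0(\Z_p)\text{ and }\gamma\notin Y^0\text{ modulo }p
\ \Longrightarrow\ \gamma\in\mathcal U(\cO_v)\text{ for all }v\mid p.
\end{equation}

Every non-empty open subset of $U(\A^S)$ contains a set
$$\Omega=\prod_{v\in V\setminus S}\Omega_v\times\prod_{v\notin V}
\mathcal U(\cO_v),$$
where the $\Omega_v\subseteq U(k_v)$ are open and non-empty, and $V$
comes as above from an integer $D$ which is as divisible as we wish. We
arrange that \eqref{norm} holds for $p\nmid D$, and that R1--R3 hold for
the pair $(G^0,Y^0)$ and $p\nmid D$. We have to find a rational point in
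$\Omega$.

Choose non-empty open sets $O_1$ and $O_2$ with
$O_1O_2\subseteq\prod_{v\in V\setminus S}\Omega_v$. Let $\nu^{(1)}_n$
and $\nu^{(2)}_n$ be the measures given by Proposition \ref{measures}
for $O_1$ and $O_2$, with common constants. By that proposition and R2,
there are $\theta$ and $K$ such that both measures are $e^{an}$-spread
for large $n$. Let $x$ and $y$ be independent, with laws
$\nu^{(1)}_{\lfloor\theta n/A\rfloor}$ and $\nu^{(2)}_n$. The product
$xy$ always lies in $\Omega_v$ for $v\in V\setminus S$.

By Proposition \ref{sieve} there are $C,c>0$, independent of $P$ and
$n$, such that
$$\prob\big(xy\in Y^0\text{ modulo some }p>P,\ p\nmid D\big)\le
C(P^{-1}+e^{-cn}).$$
For fixed $P$, part 2 of Proposition \ref{measures} shows that $xy$
equidistributes modulo the product of the primes $p\le P$ with
$p\nmid D$. So the probability that $xy\notin Y^0$ modulo each of these
primes tends to a limit which is at least
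$$c_0=\prod_{p\nmid D}\Big(1-\frac{|Y^0_p|}{|G^0_p|}\Big).$$
By R2 we have $c_0>0$. Fix $P>2C/c_0$ and take $n$ large. Then with
positive probability $xy\notin Y^0$ modulo every prime $p\nmid D$. By
\eqref{norm} such a point $xy$ lies in $\Omega$. This proves part 1.

We turn to part 2, where only the `if' direction needs a proof. Spread
$G$, $X$, $U$ and the action out to models $\mathcal G$, $\mathcal X$
and $\mathcal U$ outside finitely many places. For a geometric point $x$
of $X$ the orbit map $G\to X$ is flat, so $\{h\in G:hx\notin U\}$ has
codimension at least two. These sets are the fibers of a single morphism
of finite type. Hence, for almost all $v$ and uniformly in
$x\in\mathcal X(\cO_v)$, the reduction of $hx$ lies outside $\mathcal U$
for only $O(q_v^{\dim G-2})$ points $h$ of $\mathcal G$ over the residue
field, where $q_v$ is the order of that field. By the Lang--Weil
estimate and Hensel's lemma, for almost all $v$,
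\begin{equation}\label{local}
\text{for every }x\in\mathcal X(\cO_v)\text{ there is }h\in\mathcal
G(\cO_v)\text{ with }hx\in\mathcal U(\cO_v).
\end{equation}

Take a point of $U(\A^S)$ whose image lies in the closure of $X(k)$. Let
$\Omega=\prod_{v\in V\setminus S}\Omega_v\times\prod_{v\notin V}\mathcal
U(\cO_v)$ be a basic neighborhood of it, where $V$ is so large that
\eqref{local} holds outside $V$. By assumption there is $x_0\in X(k)$
which lies in $\Omega_v$ for $v\in V\setminus S$ and in
$\mathcal X(\cO_v)$ for $v\notin V$. Put $U'=\{h\in G:hx_0\in U\}$. The
conditions
$$h_vx_0\in\Omega_v\ \ (v\in V\setminus S),\qquad h_v\in\mathcal
G(\cO_v),\ \ h_vx_0\in\mathcal U(\cO_v)\ \ (v\notin V)$$
define an open subset of $U'(\A^S)$. It is non-empty, since we can take
$h_v=1$ for $v\in V\setminus S$ and use \eqref{local} elsewhere. By part
1 it contains a point $h\in U'(k)$, and then $hx_0\in U(k)\cap\Omega$.
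\end{proof}

{\flushleft{\bf Remark.}} Proposition \ref{sieve} does not assume that
$G$ is semisimple. It needs only two independent factors which are well
distributed modulo primes up to a fixed power of their heights. This is
also the limit of the method. A finitely generated subgroup of a torus
has only a power of $\log R$ elements of height at most $R$, so it
carries no $R$-spread measure for large $R$. Thus we obtain nothing
about problems such as the coprimality of $2^n-1$ and $3^n-1$. Nor do we
answer Wittenberg's question for varieties without a transitive group
action.

\end{document}
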